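\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\setlist{itemsep=0.1em, topsep=0.3em, parsep=0.1em}

\title{A short proof that grids have almost linear size-Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We give a short, self-contained proof that the $\sqrt{n} \times \sqrt{n}$
  grid has size-Ramsey number $n^{1+o(1)}$, which simplifies and strengthens
  the $O(n^{5/4})$ bound of Conlon, Nenadov, and Truji\'{c}.
\end{abstract}

\section{Introduction}

The \emph{size-Ramsey number} $\hat r(H)$ of a graph $H$, introduced by
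Erd\H{o}s, Faudree, Rousseau, and Schelp~\cite{EFRS}, is the least number of
edges in a host graph which contains a monochromatic copy of $H$ however its
edges are $2$-coloured. Beck~\cite{Beck} proved that for paths it is linear in
the number of vertices, and the same is now known for cycles~\cite{HKL} and for
all graphs of bounded degree and bounded treewidth~\cite{KLWY}. A bound on the
degree alone is not enough, as R\"{o}dl and Szemer\'{e}di~\cite{RS} showed.

The standard example of a graph with bounded degree and large treewidth is the
\emph{$s \times s$ grid}, the subgraph of the square lattice $\Z^2$ induced by
$[s]^2$. Throughout, $n = s^2$ denotes its order. The general theorem of
Kohayakawa, R\"{o}dl, Schacht, and Szemer\'{e}di~\cite{KRSS} bounds its
size-Ramsey number by $n^{7/4+o(1)}$. Clemens, Miralaei, Reding, Schacht, and
Taraz~\cite{CMRST} lowered this to $n^{3/2+o(1)}$, a bound which also follows
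from recent work of Campos, Dahia, Marciano, and Mota~\cite{CDMM} based on
containers. The best previous estimate that we know of is $O(n^{5/4})$, due to
Conlon, Nenadov, and Truji\'{c}~\cite{CNT}. Their theorem, together with its
multicolour version, is the case $\ell = 9$ of the following result, and
letting $\ell$ grow gives $n^{1+o(1)}$.

\begin{theorem}\label{thm:main}
  For all integers $r, \ell \geq 2$, there is a constant $C$ such that, for
  every square $n$, some graph with at most $Cn^{1 + 2/(\ell-1)}$ edges
  contains a monochromatic $\sqrt{n} \times \sqrt{n}$ grid in every
  $r$-colouring of its edges.
\end{theorem}

The host graph in~\cite{CNT} is a sparse random blow-up of a graph supplied by
the theorem of Haxell, Kohayakawa, and {\L}uczak~\cite{HKL} on cycles. Its
analysis requires a compatible system of sparse regular pairs and a regularity
inheritance lemma, which rests in turn on a theorem of Gerke, Kohayakawa,
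R\"{o}dl, and Steger~\cite{GKRS}. The proof below needs no random graphs and no
notion of regularity. Its host graph is explicit, and the only results it
quotes are Jensen's inequality and Bertrand's postulate.

The idea is as follows. Fix $r\ell$ directions in general position in
$\F_q^\ell$ and join two points if the line through them has one of these
directions. This graph has $O(q^{\ell+1})$ edges. By the pigeonhole principle
and averaging, for any colouring we can take $\ell$ of the directions as
coordinate axes so that a positive proportion of all boxes $\{a_1,b_1\} \times
\dotsb \times \{a_\ell,b_\ell\}$ are, say, red.

Now tile the grid by $\ell \times \ell$ blocks in $\ell$ ways, each a diagonal
shift of the one before, and give every block a label from $\F_q$. A vertex of
the grid lies in one block of each tiling, so the labels send it to a point of
$\F_q^\ell$. Every edge crosses exactly one tiling, so only one coordinate can
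change along it. Dependent random choice allows us to label the blocks greedily
so that each edge lands in a red box, with $q^{1-1/\ell}$ options for every
label. This is enough freedom to keep the images of $\Omega(q^{\ell-1})$
vertices distinct.

The ingredients all have precedents. Collecting monochromatic configurations
into a dense hypergraph and then applying dependent random choice is the
strategy of Kostochka and R\"{o}dl~\cite{KR} for Ramsey numbers of
bounded-degree hypergraphs, later refined by Conlon, Fox, and
Sudakov~\cite{CFS}. Shifted tilings are a standard device (see, e.g.,
\cite{HM}), and embeddings into a product, built one coordinate at a time,
appear in the work of Alon and Capalbo~\cite{AC} on universal graphs.

\section{Definitions and key lemmas}

For a finite set $A$, we call the elements of $A^k$ \emph{words} and regard
$A^k$ as the \emph{Hamming graph}, in which two words are adjacent when they
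differ in exactly one coordinate. That coordinate is the \emph{direction} of
the edge. A \emph{box} is a subgraph induced by a set $\{a_1,b_1\} \times
\dotsb \times \{a_k,b_k\}$ with $a_j \neq b_j$ for all $j$, and we say that the
word $(a_1,b_1,\dotsc,a_k,b_k)$ \emph{describes} this box.

We begin with a well-known consequence of the product Ramsey
theorem~\cite{GRS}. For $k = 2$, it is essentially the first case of Shelah's
cube lemma (see~\cite{CFLS}). The vertices are coloured only for the sake of
the induction.

\begin{lemma}\label{lem:box}
  For all $k \geq 0$ and $r \geq 1$, there is $M = M(k,r)$ such that every
  $r$-colouring of the vertices and edges of $[M]^k$ contains a box in which
  all vertices have the same colour and the colour of an edge depends only on
  its direction.
\end{lemma}

\begin{proof}
  The case $k = 0$ is trivial. For $k \geq 1$, let $N = M(k-1,r^2)$ and let $M
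  \geq N$ exceed the number of $r$-colourings of the vertices and edges of
  $[N]^{k-1}$. Then two layers $[N]^{k-1} \times \{a\}$ and $[N]^{k-1} \times
  \{b\}$ are coloured identically. Give $[N]^{k-1}$ their common colouring,
  but record at each vertex $x$ also the colour of the edge between $(x,a)$ and
  $(x,b)$. This takes at most $r^2$ colours. If $X$ is the box given by
  induction, then $X \times \{a,b\}$ is as required.
\end{proof}

Next, we define the host graph $\Gamma = \Gamma(r,\ell,q)$. Let $k = r\ell$,
let $q > k$ be a prime, and put $g_i = (1,i,\dotsc,i^{\ell-1}) \in \F_q^\ell$
for $i \in [k]$. The vertex set of $\Gamma$ is $\F_q^\ell$, and two vertices
are adjacent if their difference is a non-zero multiple of some $g_i$. In
particular, $\Gamma$ has at most $kq^{\ell+1}$ edges.

For an $\ell$-set $I \subseteq [k]$, let $\Gamma_I$ be the spanning subgraph
formed by the edges parallel to some $g_i$ with $i \in I$. These $\ell$ vectors
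are the rows of a Vandermonde matrix, so they form a basis. We always write the
vertices of $\Gamma_I$ in this basis, which identifies $\Gamma_I$ with the
Hamming graph $\F_q^\ell$.

\begin{lemma}\label{lem:many-boxes}
  For all $r, \ell \geq 2$, there is $\alpha > 0$ such that, for every
  sufficiently large prime $q$ and every $r$-colouring of the edges of
  $\Gamma$, there are an $\ell$-set $I \subseteq [k]$ and a colour $c$ for
  which at least $\alpha q^{2\ell}$ words describe boxes of $\Gamma_I$ with all
  edges of colour $c$.
\end{lemma}

\begin{proof}
  Let $M = M(k,r)$, choose injections $f_1,\dotsc,f_k \colon [M] \to \F_q$
  independently and uniformly at random, and define $f(x) = \sum_{i \in [k]}
  f_i(x_i) g_i$ for $x \in [M]^k$. The map $f$ sends edges of $[M]^k$ to edges
  of $\Gamma$, so we may give each edge of $[M]^k$ the colour of its image. In
  the box provided by Lemma~\ref{lem:box}, some $\ell$ of the $k = r\ell$
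  directions share a colour. Hence, there is always a set $X = X_1 \times
  \dotsb \times X_k$, with $\ell$ factors of size two and the rest of size one,
  whose edges all have the same colour.

  There are at most $M^{2k}$ sets of this form. We can therefore fix $X$ and a
  colour $c$ such that, with probability at least $1/(rM^{2k})$, all edges in
  $X$ have colour $c$. Let $I$ index the factors of size two, and write $X_i =
  \{x_i,y_i\}$ for $i \in I$ and $X_i = \{x_i\}$ otherwise. If $(t_i)_{i \in
  I}$ are the coordinates of $\sum_{i \notin I} f_i(x_i)g_i$ in the basis
  $(g_i)_{i \in I}$, then $f$ maps $X$ isomorphically onto the box of
  $\Gamma_I$ described by
  \[
    \big(t_i + f_i(x_i),\ t_i + f_i(y_i)\big)_{i \in I}.
  \]
  Since $(t_i)_{i \in I}$ is independent of $(f_i)_{i \in I}$, this word is
  uniformly distributed over the $(q(q-1))^\ell \geq q^{2\ell}/2^\ell$ words
  that describe boxes. Thus, we may take $\alpha = 1/(2^\ell r M^{2k})$.
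\end{proof}

The last lemma says that words from a dense set can be spelt out letter by
letter with many options at each step, even when several words must share their
next letter. It is a simple form of iterated dependent random choice
(compare~\cite{KR} and~\cite[Section~2]{CFS}). We write $wa$ for the word $w$
followed by the letter $a$.

\begin{lemma}\label{lem:drc}
  Let $m, D \geq 1$ be integers, let $\alpha, \eta > 0$, and let $q$ be
  sufficiently large in terms of these. If $|A| = q$ and $W \subseteq A^m$ has
  size at least $\alpha q^m$, then there are non-empty sets $W_i \subseteq
  A^i$, $0 \leq i \leq m$, with $W_m = W$ and the following property. For every
  $i \in [m]$ and all $w_1,\dotsc,w_D \in W_{i-1}$, not necessarily distinct,
  at least $q^{1-\eta}$ letters $a \in A$ satisfy $w_1a,\dotsc,w_Da \in W_i$.
\end{lemma}

\begin{proof}
  Let $h = \lceil (mD+1)/\eta \rceil$ and define constants $\alpha_m = \alpha$
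  and $\alpha_{i-1} = \alpha_i^h/2$. Starting from $W_m = W$, we construct the
  sets in decreasing order of $i$ so that $|W_i| \geq \alpha_i q^i$. Given
  $W_i$, choose $a_1,\dotsc,a_h \in A$ independently and uniformly at random
  and let
  \[
    W_{i-1} = \{w \in A^{i-1} : wa_1,\dotsc,wa_h \in W_i\}.
  \]
  By Jensen's inequality, the expectation of $|W_{i-1}|/q^{i-1}$ is at least
  $\alpha_i^h$.

  Call a $D$-tuple of words in $A^{i-1}$ \emph{bad} if fewer than $q^{1-\eta}$
  letters extend all of them to words in $W_i$. A given bad tuple lies in
  $W_{i-1}$ with probability at most $q^{-\eta h}$, so the number $Y$ of bad
  tuples in $W_{i-1}$ has expectation at most $q^{mD - \eta h} \leq 1/q \leq
  \alpha_i^h/2$. Some outcome therefore satisfies
  \[
    |W_{i-1}|/q^{i-1} - Y \geq \alpha_i^h/2 = \alpha_{i-1} > 0.
  \]
  As the first term is at most $1$, this gives both $Y = 0$ and $|W_{i-1}| \geq
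  \alpha_{i-1}q^{i-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By increasing $C$, we may assume that $s = \sqrt{n}$ is large in terms of $r$
and $\ell$. Let $R = \lceil s^{1/\ell} \rceil$ and let $q$ be the least prime
with
\begin{equation}\label{eq:q}
  q^{1-1/\ell} > 4\ell^4R^2.
\end{equation}
Bertrand's postulate gives $q = O(R^{2\ell/(\ell-1)}) = O(n^{1/(\ell-1)})$, so
the number of edges of $\Gamma = \Gamma(r,\ell,q)$ is $O(q^{\ell+1}) =
O(n^{1+2/(\ell-1)})$. Fix an $r$-colouring of these edges.
Lemma~\ref{lem:many-boxes} provides a Hamming graph $\Gamma_I \subseteq
\Gamma$, a colour, say red, and a set $W \subseteq \F_q^{2\ell}$ of at least
$\alpha q^{2\ell}$ words which describe red boxes of $\Gamma_I$. We will find a
red $s \times s$ grid in $\Gamma_I$.

For $j \in [\ell]$, cut $\Z^2$ along all the lines $x = t + 1/2$ and $y = t +
1/2$ with $t \equiv j \pmod{\ell}$. The pieces are $\ell \times \ell$ squares
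of lattice points, which we call \emph{$j$-blocks}, and we write $B_j(u)$ for
the $j$-block containing $u$. Since each of the lines is cut for exactly one
$j$,
\begin{enumerate}[label=\textbf{(A\arabic*)}, ref=(A\arabic*), leftmargin=4em]
  \item\label{A:edge} adjacent points $u, v$ have $B_j(u) \neq B_j(v)$ for
    exactly one $j$ and
  \item\label{A:pair} distinct points $u, v$ have $B_j(u) \neq B_j(v)$ for at
    least one $j$.
\end{enumerate}

For each $j$, divide the $j$-blocks into black and white ones, as on a
chessboard. For every edge $e$ of the grid and every $j$, fix a black and a
white $j$-block which share a side and together contain both ends of $e$. (If
$e$ lies inside one block, add any of the four neighbouring blocks.) We say
that $e$ \emph{uses} these $2\ell$ blocks. An edge which uses a block $B$ lies
within the $5\ell^2$ points of $B$ and its four neighbours, so each block is
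used by at most $D = 10\ell^2$ edges. We ignore the unused blocks, none of
which meets the grid.

We will give each block $B$ a label $z(B) \in \F_q$. For an edge $e$, let $w(e)
= (a_1,b_1,\dotsc,a_\ell,b_\ell)$, where $a_j$ and $b_j$ are the labels of the
black and the white $j$-block used by $e$. For a vertex $u$ of the grid and $0
\leq j \leq \ell$, let
\[
  \phi_j(u) = \big(z(B_1(u)),\dotsc,z(B_j(u))\big).
\]
The next claim lists what we need from the labels. Here $\|\cdot\|$ is the
maximum norm on $\Z^2$.

\begin{claim}\label{cl:labels}
  The labels can be chosen so that
  \begin{enumerate}[label=\textup{\textbf{(B\arabic*)}}, ref=(B\arabic*),
    leftmargin=4em]
    \item\label{B:red} $w(e) \in W$ for every edge $e$ of the grid and
    \item\label{B:sep} for every $j \in [\ell]$, any two vertices $u, v$ of the
      grid with $\|u-v\| < \ell R^j$ and $\phi_j(u) = \phi_j(v)$ lie in the
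      same $j$-block.
  \end{enumerate}
\end{claim}

Let us first check that, with such labels, $\phi = \phi_\ell$ is the required
embedding into $\Gamma_I$. Suppose that $\phi(u) = \phi(v)$. As $\|u-v\| < s
\leq R^\ell$, property~\ref{B:sep} puts $u$ and $v$ in the same $\ell$-block.
But then $\|u-v\| < \ell$, so~\ref{B:sep} puts them in the same $j$-block for
every $j$, and $u = v$ by~\ref{A:pair}. Hence, $\phi$ is injective. If $e = uv$
is an edge, then $\phi(u)$ and $\phi(v)$ are distinct vertices of the box
described by $w(e)$ and, by~\ref{A:edge}, they differ in only one coordinate.
They therefore form an edge of this box, which is red by~\ref{B:red}. So the
theorem follows from the claim.

\begin{proof}[Proof of Claim~\ref{cl:labels}]
  Let $W_0,\dotsc,W_{2\ell} = W$ be given by Lemma~\ref{lem:drc} with $m =
  2\ell$, $D = 10\ell^2$, and $\eta = 1/\ell$. We assign the labels in $2\ell$
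  rounds, treating the black $j$-blocks in round $2j-1$ and the white ones in
  round $2j$. We ensure that, after round $i$, the first $i$ letters of every
  $w(e)$ form a word in $W_i$ and that, after round $2j$, property~\ref{B:sep}
  holds for $j$. The first condition holds at the start, since $W_0$ consists
  of the empty word.

  Suppose that $2j-2$ rounds are complete, so that $\phi_{j-1}$ is defined.
  Call two distinct $j$-blocks $B$ and $B'$ \emph{rivals} if there are grid
  vertices $u \in B$ and $v \in B'$ with
  \[
    \|u-v\| < \ell R^j \qquad \text{and} \qquad \phi_{j-1}(u) = \phi_{j-1}(v).
  \]
  To obtain~\ref{B:sep} for $j$, it suffices to give rivals different labels.

  Any $\ell R^{j-1} \times \ell R^{j-1}$ square of lattice points contains at
  most $\ell^2$ grid vertices with a given value of $\phi_{j-1}$. Indeed, for
  $j = 1$ the square has only $\ell^2$ points, while for $j > 1$ all such
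  vertices lie in a single $(j-1)$-block, by~\ref{B:sep} for $j-1$. For each of
  the $\ell^2$ points $u$ of a $j$-block, the points $v$ with $\|u-v\| < \ell
  R^j$ are covered by $(2R)^2$ such squares. Thus, every $j$-block has at most
  $\ell^2 \cdot (2R)^2 \cdot \ell^2 = 4\ell^4R^2$ rivals.

  In round $i \in \{2j-1, 2j\}$, we now label the blocks one at a time. The
  label of a block $B$ will be the $i$th letter of $w(e)$ for each of the at
  most $D$ edges $e$ which use $B$. The first $i-1$ letters of each of these
  words form a word in $W_{i-1}$, so at least $q^{1-1/\ell}$ labels extend all
  of them to words in $W_i$. By~\eqref{eq:q}, one of these labels has not yet
  been given to a rival of $B$, and we take it as $z(B)$. Both conditions are
  maintained, and after round $2\ell$ we have~\ref{B:red} and~\ref{B:sep}.
\end{proof}

The same proof gives Theorem~\ref{thm:main} for the grid $[s]^d$ in any fixed
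dimension $d$, with $n = s^d$ and $C$ depending also on $d$. The blocks become
cubes of side $\ell$, one takes $D = d(2d+1)\ell^d$, and $4\ell^4R^2$ is
replaced by $(2\ell^2R)^d$.

\end{document}
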